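# Limit laws for cover times of vertex-transitive graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\tau$ be the cover time of simple random walk on a finite vertex-transitive graph of bounded degree. We classify the limit laws of $\tau$, after centring and scaling, as the graph grows. Apart from the Gumbel law there are four possibilities: a Gumbel law shifted by the logarithm of a subcritical or critical multiplicative chaos on a flat torus; its analogue on a circle; the law of the area under a Brownian excursion; and the time at which Brownian local time first exceeds a given level everywhere on a circle. It follows that the fluctuations of $\tau$ always have order $t_{\rm hit}+\sqrt{t_{\rm rel}t_{\rm cov}}$. The recently established limit law for $\mathbb Z_N^2$ is one member of this list, and our proof is independent of that result.

## 1. Introduction

This paper classifies the limit laws for cover times of vertex-transitive graphs of bounded degree, and says which graphs produce which law.

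### 1.1. Covering a symmetric graph

Let $\Gamma$ be a connected vertex-transitive graph with vertex set $V$, $n=|V|$ and diameter $D$. Let $X$ be simple random walk on $\Gamma$ with jump rate one, $T_x$ the hitting time of $x$, and $\tau=\max_xT_x$. Write $t_{\rm cov}=\mathbf E\tau$, $t_{\rm rel}$ for the inverse spectral gap, and $H$ for the mean of $T_x$ from a uniform start. The maximal hitting time satisfies $H\le t_{\rm hit}\le 2H$.

Dembo, Peres, Rosen and Zeitouni [14] proved that $\tau\sim\frac4\pi N^2(\log N)^2$ on $\mathbb Z_N^2$, and recorded Aldous's question of finding a limit law. The second-order term was found in [1, 5], and tightness on the sphere in [6]. Limit laws were obtained first for the binary tree [13, 15]. In 2026 they were proved by Louidor and Saglietti [21] for wired planar domains, by Zhou [33] for $\mathbb Z_N^2$, and by Dembo, Rosen and Zeitouni [16] for Brownian motion on the torus.

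On $\mathbb Z_N^d$ with $d\ge3$ the limit is Gumbel, by a theorem of Belius [4]. The strongest general result is due to Berestycki, Hermon and Teyssier [8]: for transitive graphs of bounded degree, $\tau/t_{\rm hit}-\log n$ converges to a standard Gumbel variable if and only if $D^2\log n=o(n)$. We treat all the remaining graphs.

The limits are built from the following independent objects.

- $\mathsf G$ is a standard Gumbel variable.
- For a flat two-dimensional torus $\mathbb T$ and $0<\gamma\le2$, $M_\gamma(\mathbb T)$ is the total mass of the multiplicative chaos $e^{\gamma h}dz$. Here $h$ is the zero-average free field, with covariance $\log(1/|z-z'|)+O(1)$. For $\gamma=2$ this is the critical chaos. Deterministic normalizing factors play no role.
- $W$ is a standard Brownian bridge on $\mathbb R/\mathbb Z$ minus its average. By Vervaat's transformation, $\max W$ is distributed as the area under a normalized Brownian excursion.
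- $\mathsf T_\theta=\inf\{t:\min_z\mathsf L_t(z)>\theta\}$, where $\mathsf L$ is the occupation density of standard Brownian motion on $\mathbb R/\mathbb Z$.

Put $\sigma=2\pi\sqrt{2t_{\rm rel}t_{\rm cov}}$.

**Theorem 1.1.** *Every sequence of connected vertex-transitive graphs of bounded degree with $n\to\infty$ has a subsequence along which, for suitable constants $c_n$, one of the following holds:*

(i) $(\tau-c_n)/H\Rightarrow\mathsf G$;

(ii) $(\tau-c_n)/H\Rightarrow\mathsf G+\log M_\gamma(\mathbb T_\infty)$, *for a flat torus $\mathbb T_\infty$ and some $\gamma\in(0,2]$;*

(iii) $(\tau-c_n)/H\Rightarrow\mathsf G+\log\int_0^1e^{\beta W(z)}dz$, *for some $\beta\in(0,\infty)$;*

(iv) $(\tau-c_n)/\sigma\Rightarrow\max W$;

(v) $\tau/(2\pi^2t_{\rm rel})\Rightarrow\mathsf T_\theta$, *for some $\theta\in[0,\infty)$.*

Case (i) is the theorem of [8]. We do not compute $c_n$, and in that respect [33] says more about $\mathbb Z_N^2$.

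### 1.2. Which graph has which law

When $n=O(D^2\log n)$, the walk resembles at large scales a standard Brownian motion on a flat torus $\mathbb T$ (Lemma 2.1). Let $|\mathbb T|$ be its area, $w$ the length of its shortest closed geodesic, and $\ell=|\mathbb T|/w$. If $w/\ell\to0$, the torus collapses to a circle. Theorem 1.1 follows from the next statement by passing to subsequences.

**Theorem 1.2.** *If $D^2\log n=o(n)$, then* (i) *holds. Suppose instead that $n=O(D^2\log n)$.*

(a) *If $t_{\rm cov}=O(t_{\rm rel})$, then* (v) *holds along a subsequence.*

(b) *If $t_{\rm cov}/t_{\rm rel}\to\infty$ and $\sigma/H\to\infty$, then* (iv) *holds.*

(c) *If $t_{\rm cov}/t_{\rm rel}\to\infty$ and $\sigma/H\to\beta<\infty$, then $\beta>0$. If also $w/\ell\to0$, then* (iii) *holds with this $\beta$. If instead $\mathbb T$, rescaled to unit area, converges to $\mathbb T_\infty$, then* (ii) *holds with*
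$$\gamma^2=\lim\frac{2|\mathbb T|\log n}{\pi H}.$$

**Corollary 1.3.** *For connected vertex-transitive graphs of bounded degree with $n\to\infty$, the variables*
$$\frac{\tau-\operatorname{median}(\tau)}{t_{\rm hit}+\sqrt{t_{\rm rel}t_{\rm cov}}}$$
*are tight, and none of their limit laws is degenerate.*

All four new types already occur among products of cycles. Standard Green function estimates give the following table, in which $g_3$ is the Green function of $\mathbb Z^3$ at the origin.

| Graph | Range | Law |
|---|---|---|
| $\mathbb Z_N^2\times\mathbb Z_k$ | $k/\log N\to a\in[0,\infty)$ | (ii), $\gamma^2=12/(3+\pi g_3a)$ |
| $\mathbb Z_N\times\mathbb Z_k^2$ | $k^2/(N\log N)\to a\in(0,\infty)$ | (iii) |
| $\mathbb Z_N\times\mathbb Z_k$ | $N/\log^2N\ll k\ll N$ | (iv) |
| $\mathbb Z_N\times\mathbb Z_k$ | $k=O(N/\log^2N)$ | (v) |

### 1.3. The method in outline

Sharp barrier estimates down to the lattice scale are not available here, because the small-scale structure of $\Gamma$ is unknown. We avoid them in three steps.

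First, we represent $\sqrt{2\tau}$ approximately as the maximum of a stationary family of local increasing functionals of the continuum free field. The construction combines Nummelin splitting [25] with the random-current description of loop soups [20, 23, 31]. Isomorphism theorems were brought to cover times by Ding, Lee and Peres [17], and were used for limit laws in [13, 21].

Second, we show that the logarithm of the right tail of any such maximum is almost convex. A first-order bound far out in the tail can therefore be carried back to bounded distance from the median. The input is a multi-scale second moment estimate in the manner of [14], needed only up to polynomial factors. The idea that a flat stretch of the tail must propagate comes from Bramson and Zeitouni [11].

Third, Cameron–Martin shifts force every subsequential limit to be a Cox process, and a size-biasing argument identifies its intensity. These arguments are in the spirit of Biskup and Louidor [9] and Shamov [29].

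Section 2 constructs the torus, and Section 3 carries out the first step. The tail estimate is proved in Section 4. Section 5 proves (ii), leaving the identification of the intensity to Section 6. Sections 7 and 8 treat collapsing tori. We close with some remarks and questions.

## 2. Heat kernel estimates and first-order asymptotics

The letters $c,C$ denote positive constants that may change from line to line. For random variables, $o(\cdot)$ and $O(\cdot)$ are meant in probability. Put
$$q_t(x,y)=n\mathbf P_x(X_t=y),\qquad g(x,y)=\int_0^\infty(q_t(x,y)-1)\,dt .$$
Then $g(x,x)=H$, and $H-g(x,y)=\mathbf E_xT_y\ge n/2$ for $x\ne y$. Let $\phi$ be the centred Gaussian field with covariance $g$. Zhai's concentration theorem [32] and the Aldous–Brown inequalities [2] give, respectively,
$$\big\|\sqrt{2\tau}-\mathbf E\max\phi\big\|_{L^2}\le C\sqrt H,\tag{2.1}$$
$$\mathbf P(\tau>t)\le ne^{-t/(H+t_{\rm rel})}.\tag{2.2}$$
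Let $\mathcal E$ be the Dirichlet form with respect to the uniform law. Averaging a geodesic over the automorphism group gives
$$\operatorname*{average}_{a\in\operatorname{Aut}\Gamma}\,(F(ax)-F(ay))^2\le Cd(x,y)^2\mathcal E(F).\tag{2.3}$$
In particular $t_{\rm rel}\le CD^2$.

If $D^2\log n=o(n)$, then $t_{\rm hit}-H=-\min g\le t_{\rm rel}(1+\log n)=o(H)$. So (i) follows from [8], and $\sigma=o(H)$. **From now on we assume $n\le CD^2\log n$.**

For a flat torus $\mathbb T$, let $q^{\mathbb T}$ and $g^{\mathbb T}$ be the corresponding kernels for standard Brownian motion, with densities taken relative to normalized area.

**Lemma 2.1.** *Fix $\lambda\in(0,1/2]$. There are a flat two-dimensional torus $\mathbb T$ with $\ell\asymp D$, a map $\Phi:V\to\mathbb T$, and a normal subgroup $G_0$ of $\operatorname{Aut}\Gamma$ with boundedly many orbits, such that the following hold.*

(a) *Through $\Phi$, the group $G_0$ acts by translations, and these form a $C$-dense subgroup of $\mathbb T$.*

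(b) *$\Phi(X_t)$ is the projection of a planar martingale with bounded jumps, occurring at rate at most one.*

(c) *With $d_*=D^\lambda+\min(D^{0.6},n/|\mathbb T|)$ we have $d(x,y)\le C(|\Phi x-\Phi y|+d_*)$, and for $t\ge d_*^2\log^2n$,*
$$|q_t(x,y)-q^{\mathbb T}_t(\Phi x,\Phi y)|\le \frac C{\sqrt t}\Big(\frac{|\mathbb T|}t+\frac D{\sqrt t}\Big)e^{-ct/D^2}.$$

*Moreover $t_{\rm rel}\sim\ell^2/(2\pi^2)$.*

The metric analogue of this statement is due to Benjamini, Finucane and Tessera [7]. We take $\lambda=1/2$ unless stated otherwise.

**Proof of Lemma 2.1:** Since $n\le D^3$, the structure theorem of Tessera and Tointon [30, Corollary 2.4] applies. It gives a normal subgroup of $\operatorname{Aut}\Gamma$ whose orbits have diameter at most $D^\lambda$. The quotient group acts on the quotient graph with bounded stabilizers, and has a nilpotent normal subgroup $N$ of bounded index and step. As the degree is bounded, $N$ has boundedly many generators, each moving a base vertex a bounded distance, and its word diameter is $O(D)$.

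Every element of $[N,N]$ has length $O(\min(\sqrt D,|[N,N]|))$. Indeed, in each quotient of the lower central series after the first, bilinearity writes any element as a bounded product of powers $[u,s]^e$ of simple commutators, with $|e|\le C\min(D,|[N,N]|)$. Since $[u,s]^{ab}\equiv[u^a,s^b]$, such a power is represented by a word of length $O(\sqrt{|e|})$. Induction along the series proves the claim.

Divide by $[N,N]$, and then by the subgroup of $N/[N,N]$ generated by the vertex stabilizers. The latter subgroup moves every vertex a bounded distance, because $N/[N,N]$ is abelian with boundedly many orbits. We obtain normal subgroups $G_1\le G_0$ of $\operatorname{Aut}\Gamma$ such that $G_0/G_1$ is abelian and acts freely, with boundedly many orbits, on $\bar V=V/G_1$. The orbits of $G_1$ have diameter at most
$$d_1=C\big(D^\lambda+\min(\sqrt D,n/|\bar V|)\big).$$
By (2.3), the Laplacian is at least $c/d_1^2$ on functions with mean zero on every $G_1$-orbit.

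The walk projects to a symmetric chain on $\bar V$. Split each edge of this chain into two parallel edges, one for each orientation, so that the action has no inversions. Then $\bar V$ is an abelian cover of one of finitely many weighted graphs. It is therefore the quotient of the maximal abelian cover, which is $\mathbb Z^p$-periodic with $p\ge2$, by a sublattice $\Lambda_0$.

Realize the periodic graph in $\mathbb R^p$ by an equivariant harmonic map $\tilde\Phi$, and choose the Euclidean structure in which the asymptotic covariance is the identity (see [19]). Each character of $\mathbb Z^p/\Lambda_0$ gives a Hermitian matrix of bounded size, depending analytically on the character. Hence all eigenvalues on $\bar V$ exceed $c$, except for one for each frequency $\xi$ of $\mathbb R^p/\Lambda_0$ with $|\xi|\le c$. That eigenvalue is $\frac12|\xi|^2(1+O(|\xi|))$, and its normalized eigenfunction is $e^{i\xi\cdot\tilde\Phi}(1+O(|\xi|))$.

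Let $1/D_1\le\dots\le1/D_p\le C$ be the successive minima of the frequency lattice. By transference and Minkowski's theorem, $D_1\asymp D$ and $\prod D_i\asymp|\bar V|$. Let $\mathbb T$ be the quotient torus whose frequencies are those in the plane of the first two minima, and let $\Phi$ be the induced map. Then $|\mathbb T|\asymp D_1D_2\le C|\bar V|$, so $d_1\le Cd_*$. If $p\ge3$, the fibres of $\mathbb R^p/\Lambda_0\to\mathbb T$ have diameter $O(D_3)$, and $D_3\le C\min(\sqrt{n/D},n/|\mathbb T|)\le Cd_*$.

This proves (a), (b) and the distance bound. Every eigenvalue not attached to a frequency of $\mathbb T$ is at least $c/d_*^2$, which gives the formula for $t_{\rm rel}$. The difference of the heat kernels is at most
$$Ct^{-1/2}\sum_{\xi\ne0}e^{-t|\xi|^2/8}+Cne^{-ct/d_*^2},$$
where the sum is over the frequencies of $\mathbb T$. This gives (c). ∎

**Lemma 2.2.** *For $t\ge1$,*
$$|q_t(x,y)-1|\le C\Big(\frac n{t^{3/2}}+\frac{|\mathbb T|+D^{1.8}}t+\frac D{\sqrt t}\Big)e^{-ct/D^2}.$$
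*Furthermore $H\asymp n+|\mathbb T|\log n+D^2$.*

**Proof of Lemma 2.2:** It suffices to take $x=y$. Let $a_0=C(w+D^{0.8})$. For $t\ge a_0^2$ use Lemma 2.1(c).

Write $\mathsf v(a)$ for the size of a ball of radius $a$ in $\Gamma$. Lemma 2.1 gives $\mathsf v(a_0)\ge cna_0/D$. By [30, Corollary 1.5], if $a\ge C$ and $\mathsf v(a)\le a^3/C$, then $\mathsf v(a')\le C(a'/a)^2\mathsf v(a)$ for all $a'\ge a$. Hence
$$\mathsf v(a)\ge c\min\big(a^3,\,a^2n/(Da_0)\big),\qquad a\le a_0 .$$
The number of eigenvalues below $u$ is at most $4n/\mathsf v(c/\sqrt u)$, as in [24]: by (2.3), the kernel of the spectral projection is at least half its diagonal value on a ball of radius $c/\sqrt u$. Summing $e^{-tu}$ over the eigenvalues proves the bound for $t\le a_0^2$. Integration gives the upper bound on $H$.

Conversely, $H$ is the sum of the inverse nonzero eigenvalues, so $H\ge\max((n-1)/2,t_{\rm rel})$. If $w\ge D^{0.9}$, integrating Lemma 2.1(c) over $[D^{1.5},w^2]$ gives $H\ge c|\mathbb T|\log n$. Otherwise $|\mathbb T|\log n\le D^2$. ∎

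Thus $\gamma_n=(2|\mathbb T|\log n/\pi H)^{1/2}$ is bounded. We pass to a subsequence along which $\gamma_n\to\gamma$, and along which either $D^2=o(H)$ or $D^2\asymp H$. Passing to subsequences is harmless in Theorem 1.2(b) and (c), since $c_n$ can be chosen by matching medians.

**Lemma 2.3.** *If $D^2=o(H)$ and $\gamma>0$, then $\gamma\le2$ and $\tau/(H\log n)\to1$ in $L^1$.*

**Proof of Lemma 2.3:** Here $|\mathbb T|\ge c\max(n,D^2)/\log n$ and $\log n\sim2\log D$. Apply Lemma 2.1 again with a small $\lambda$. Comparing $q_t(x,x)$ at $t=D^{1.5}$ shows that the new torus has asymptotically the same area. Its heat kernel estimate therefore holds for all $t\ge D^{3\lambda}$. Integrating it gives $H\ge(1-2\lambda)|\mathbb T|\log n/2\pi$, whence $\gamma\le2$.

Suppose $a=|\Phi x-\Phi y|\ge D^{2\lambda}$. By Lemma 2.1(b) and Bernstein's inequality, times before $D^{3\lambda}$ contribute $o(H)$ to $g(x,y)$. Thus $g(x,y)\le\frac{|\mathbb T|}\pi\log(D/a)+o(H)$. Since $\gamma\le2$,
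$$\mathbf E(\phi_x-\phi_y)^2\ge2H\Big(\frac{\log a}{\log D}-o(1)\Big).$$
Restrict $\phi$ to an approximate square grid of mesh $D^{3\lambda}$, with $N=\lfloor D^{1-4\lambda}\rfloor$ points on a side. The planar discrete free field on such a grid, normalized to have increments of variance at most $2\log|i-j|+C$, has expected maximum $(2+o(1))\log N$ by [10]. The Sudakov–Fernique inequality gives $\mathbf E\max\phi\ge(1-5\lambda)\sqrt{2H\log n}$. Since always $\mathbf E\max\phi\le\sqrt{2H\log n}$, the lemma follows from (2.1). ∎

Let $\Theta:\mathbb T\to\mathbb R/\mathbb Z$ be the projection along the shortest closed geodesics, and write $\Theta x$ for $\Theta\Phi x$. Suppose $w=o(\ell)$, and cut off $g^{\mathbb T}$ smoothly at a wavelength between $cw$ and $o(\ell)$. By its Fourier series, the resulting Gaussian field has the covariance of $\sqrt2\,\ell\,W\circ\Theta$ up to $o(D^2)$, and increments of variance at most $CD|z-z'|$. By Dudley's bound it can be coupled with $\sqrt2\,\ell\,W\circ\Theta$ with uniform error $o(D)$. We say that a field with such a coupling is *close to the bridge*.

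## 3. The cover time as the maximum of a local field

In Sections 3–7 we assume $D^2=o(H)$. Put
$$b_0=\sqrt{2H\log n},\qquad v=b_0/H .$$
Near $b_0$, a change of $y/v$ in $\sqrt{2\tau}$ corresponds to a change of about $yH$ in $\tau$.

Choose $\epsilon=\epsilon_n\to0$ with $\epsilon\ge\max(D^2/H,(\log n)^{-1/100})$. If $\gamma=0$, require also $\epsilon\ge\gamma_n^2$. If $\gamma>0$, require $\mathbf P(\sqrt{2\tau}>(1-\epsilon)b_0)\to1$, as Lemma 2.3 permits. Set
$$K=\epsilon^{1/4}\log n,\qquad Y=\epsilon^{1/2}\log n,\qquad \rho=De^{-K},\qquad r=\rho\log^4n .$$
Let $h$ be the Gaussian field on $\mathbb T$ with covariance $g^{\mathbb T}$. For a field $f$, let $\bar f(z)$ be its average over the ball $B(z,\rho)$.

**Lemma 3.1.** *There is a random family of functionals $\xi_x(f)\in[-\infty,\infty]$, $x\in V$, independent of the Gaussian fields to which it will be applied, with the following properties. Write $\xi_U=\max_{x\in U}\xi_x$ and $\Psi(b)=\mathbf P(\xi_V(h)>b)$.*

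**(P1)** *$\xi_x(f)$ is a nondecreasing function of the restriction of $\bar f$ to $B(\Phi x,r/2)$, and $\xi_x(f+c)=\xi_x(f)+c$. Subfamilies whose images under $\Phi$ are more than $2r$ apart are independent. The law of the family is invariant under $G_0$, acting on both $x$ and $f$.*

**(P2)** *Uniformly in $U,f,b$ and $y\ge0$,*
$$\mathbf P(\xi_U(f)>b+y/v)\ge e^{-(1+o(1))y}\,\mathbf P(\xi_U(f)>b).$$

**(P3)** *Uniformly for $|b/b_0-1|\le\epsilon^{1/3}$,*
$$\Psi(b+o(1/v))-o(1)\le\mathbf P(\sqrt{2\tau}>b)\le\Psi(b-o(1/v))+o(1).$$

**(P4)** *If $y\asymp Y$, then $\Psi(b_0+y/v)\le e^{-(1-o(1))y}$.*

**(P5)** *Suppose $\gamma=0$, $|b/b_0-1|\le\epsilon^{1/3}$ and $|\bar f|\le\epsilon^{2/5}b_0$. Then, uniformly for bounded $y$ and $x\neq x'$,*
$$\mathbf P(\xi_x(f)>b)=n^{-(b/b_0)^2+O(\epsilon^{2/5})},\qquad \mathbf P(\xi_x(f)>b+y/v)\sim e^{-y}\,\mathbf P(\xi_x(f)>b),$$
$$\mathbf P(\xi_x(f)>b,\ \xi_{x'}(f)>b)\le n^{-2H/(H+g(x,x'))+O(\epsilon^{1/3})}.$$

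**Proof of Lemma 3.1:** Fix a large $R$, on which constants may depend, and a small $\delta$. We prove the lemma with additional errors $O(\delta/v)$ and $O(1/R)$ in (P3). Letting $R\to\infty$ and $\delta\to0$ slowly then gives the statement.

Call an event negligible if its probability is $O(n^{-100})$. Put $s=\rho^2$ and $\Sigma^2=D^2+K|\mathbb T|$. By Lemma 2.2,
$$\Sigma^2=o(H),\qquad H\le C\Sigma^2\log n,\qquad\int_{s/\log n}^\infty|q_t(x,y)-1|\,dt\le C\Sigma^2.\tag{3.1}$$

*Step 1: hubs and excursions.* In each of $\lceil\log^2n\rceil$ rounds, sample a Poisson set on $\mathbb T$ with mean one point per ball of radius $R\rho$. Accept a point if no other point of its round, and no previously accepted point, lies within $R\rho$ of it. Call the accepted points $z_i$ *hubs*.

The hubs are $R\rho$-separated, their law is translation invariant, and the rule has range $o(r)$. Outside a negligible event they are $3R\rho$-dense. We condition on them, and assume that they are dense except in the proofs of (P1) and (P2).

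Let $\mu_i$ be the uniform law on $\Phi^{-1}B(z_i,\rho)$. This set has $(1+O(1/\rho))\omega n$ vertices, where $\omega$ is the normalized area of a ball of radius $\rho$. Cut the trajectory into *steps* at the times of a Poisson process of rate $1/s$. Let $\mathsf m$ be the law of a step in stationarity.

For $t\asymp s$ and $|\Phi x-\Phi y|=O(\rho)$, Lemma 2.1 gives $q_t(x,y)\asymp1/\omega$, and the upper bound holds for all pairs. Take $x,y$ in the support of $\mu_i$. Splitting at time $t/2$ and using Doob's inequality shows that paths leaving $\Phi^{-1}B(z_i,C_0\rho)$ contribute at most $C/(C_0^2\omega)$ to $q_t(x,y)$. Thus, for constants $C_0,c_0$ independent of $R$, the steps from $x$ to $y$ that stay in this set have $\mathsf m$-mass at least $c_0\omega\mu_i(x)\mu_i(y)$.

*Mark* such steps with the label $i$, with a probability depending only on $(x,y)$, so that the marked mass is exactly $c_0\omega\mu_i(x)\mu_i(y)$. Steps labelled $i$ occur at rate $\kappa=c_0\omega/s$, and $1/\kappa\le C\Sigma^2$. After one of them the walk restarts from $\mu_i$, independently of the past.

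An *excursion* is the part of the path between two consecutive marked steps. Let $\nu_{ij}$ be the intensity, per unit time, of excursions from label $i$ to label $j$, and let $c_{ij}$ be its total mass. The labels form a Markov chain, and given the labels the excursions are independent with laws $\nu_{ij}/c_{ij}$. Time reversal exchanges $\nu_{ij}$ and $\nu_{ji}$.

The heat kernel lower bound gives $c_{ij}\ge c\kappa$ when $|z_i-z_j|\le7R\rho$. It also shows that, from any state, a mark occurs within two steps with probability at least $c$. Hence excursions that last longer than $s\log^3n$, or whose image has diameter above $r/10$, have superpolynomially small intensity.

Marked steps never visit
$$V_0=V\setminus\bigcup_i\Phi^{-1}B(z_i,C_0\rho).$$
Averaging over the hubs, $\mathbf P(x\notin V_0)=O(1/R)$, with a constant independent of $R$.

For $U\subset V_0$, let $\nu(U)$ be the total intensity of excursions that meet $U$. Then
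$$\nu(x)\le\frac1{H-C\Sigma^2},\qquad\nu(\{x,x'\})\ge\frac2{H+g(x,x')+C\Sigma^2},\tag{3.2}$$
where $x=x'$ is allowed. The first bound holds for any set of hubs: steps visiting $x$ occur at rate $1/\int_0^\infty e^{-t/s}q_t(x,x)\,dt$, and (3.1) applies. For the second, excursions spend time at each vertex of $V_0$ at rate $1/n$. After hitting $x$, the expected time at $y$ before the next mark is at most
$$\frac1n\Big(1+\int_0^{s\log^3n}q_t(x,y)\,dt\Big)\le\frac{g(x,y)+C\Sigma^2}n .$$
Decomposing at the first visit to $\{x,x'\}$ proves (3.2).

*Step 2: the functionals.* Let $\eta_i$ be independent centred Gaussian variables with variances $sn/|\operatorname{supp}\mu_i|+1/\kappa\le C\Sigma^2$. Put
$$b_1=\big(1+\epsilon^{1/4}+(\Sigma^2/H)^{1/4}\big)b_0,\qquad u_i(b)=\min\big((b-\bar f(z_i)-\eta_i)^+,\,b_1\big).$$
Take a Poisson process of excursions with intensity $\frac12\sum_{i,j}u_i(b)u_j(b)\nu_{ij}$, restricted to those whose image has diameter at most $r/10$. Couple these processes monotonically in the intensity. For $x\in V_0$, let $\xi_x(f)$ be the infimum of those $b$ for which $x$ is visited. For $x\notin V_0$, put $\xi_x=-\infty$.

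Property (P1) holds by construction. Raising $b$ by $y/v$ adds independent excursions, which meet a given unvisited vertex with intensity at most $b_1y\nu(x)/v\le(1+o(1))y$. This proves (P2).

Under the assumptions of (P5) we have $\Sigma^2\le C\epsilon H$, and $u_i(b)=b+O(\epsilon^{2/5}b_0)$ outside a negligible event. Then (P5) follows from (3.2) and the Poisson avoidance formula.

*Step 3: the field at the hubs, and the clock.* Form a network whose vertices are $V$ and the hubs. Join $x$ to $y$ with conductance $1/s$ times the $\mathsf m$-mass of unmarked steps from $x$ to $y$. Join $x$ to hub $i$ with conductance $\kappa\mu_i(x)$. The sequence of steps is a walk on this network, in which a marked step is a passage through a hub. Its trace on the hubs has conductances $c_{ij}$.

Its trace on $V$ has conductances $\mathsf m(x,y)/s$. An eigenvalue $u$ of $\Gamma$ thereby becomes $u/(1+su)$, whose inverse is $1/u+s$. Modulo constants, the free field of the network is therefore $\phi$ plus white noise of variance $sn$ on $V$. At the hubs it has the law of $(\langle\phi,\mu_i\rangle+\eta_i)_i$.

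Let $\varpi$ be the hitting distribution of the hubs from a uniform start. The $\varpi$-average of this field has variance $O(s)$. Indeed, its average over $V$ has variance $s$. The difference of the two averages has variance $s$ times the mean number of steps needed to reach a hub.

The covariances of $\langle\phi,\mu_i\rangle$ and of $\bar h(z_i)$ differ by $O(D^{1.6})$. Times below $D^{1.5}$ contribute at most $CD^{1.5}/\omega$ to each, and later times are compared by Lemma 2.1(a) and (c). There are only $n^{o(1)}$ hubs. It follows that, in a suitable coupling and outside a negligible event,
$$\text{the hub field minus its $\varpi$-average equals }-\bar h(z_i)-\eta_i+o(1/v)\text{ for all }i.\tag{3.3}$$
The same computation shows that effective resistances between hubs are at most $C\Sigma^2$.

Give the network walk independent exponential holding times, with rates equal to the total conductances. Let $L_y$ be the time spent at $y$, and define the clock $T=\sum_i\varpi_iL_i$. Outside a negligible event,
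$$T\text{ differs from real time by }o(H)\text{ during the first }10b_0^2/s\text{ steps.}\tag{3.4}$$
To see this, note that real time and $\bar L=\frac1n\sum_{x\in V}L_x$ each increase by independent exponentials of mean $s$ per step. Let $F(y)\le Cs$ be the expected increase of $\bar L$ before a hub is reached from $y$. By reversibility, $F+\bar L-T$ is a martingale along the network walk, and its increments are subexponential on scale $s$. All deviations are thus at most $b_0\rho\log^2n=o(H)$.

Fix a hub $o$. In the clock $T$, mean hitting times of $o$ are at most $C\Sigma^2$, by the commute time identity. Hence the increase of $L_o$ over any clock interval of length $t$ has
$$\text{mean }t+O(\Sigma^2)\quad\text{and variance }O(\Sigma^2t+\Sigma^4).\tag{3.5}$$
The variance bound follows from the mean by Kac's moment formula.

*Step 4: the coupling.* Run the hub chain from $o$ until $L_o=a^2/2$, and let $\mathcal W$ be its family of excursions. Take an independent loop soup of intensity $1/2$ for the hub chain killed at $o$. Attach an independent excursion to each of its jumps, including jumps from a hub to itself. Let $\mathcal W^+$ be the union of the two families. We use the following facts from [20, 23, 31].

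- The soup has occupation field $\psi^2/2$, where $\psi$ is the hub field pinned at $o$. Its mean number of jumps from $i$ to $j$ is $\frac12c_{ij}\mathbf E\psi_i\psi_j\le C\Sigma^2c_{ij}$.
- The total occupation field is $L+\psi^2/2=u^2/2$, where $u-a$ has the law of $\psi$.
- Given $|u|$, the total numbers of jumps along the edges $\{i,j\}$ are independent Poisson variables of means $c_{ij}|u_iu_j|$, conditioned to have even sum at every hub. The numbers of jumps from $i$ to $i$ are independent Poisson variables of means $c_{ii}u_i^2/2$.

Let $a\in[b_0/2,2b_0]$. Outside a negligible event, $u_i=(1+o(1))a$ for all $i$. Choose a spanning tree of the hubs with $c_{ij}\ge c\kappa$ on its edges. The Poisson means $J_e$ on these edges are at least $cb_0^2/\Sigma^2\gg\log n$.

The counts off the tree determine the parities on the tree. Their law therefore has density proportional to $\prod_e(1\pm e^{-2J_e})$ with respect to independent Poisson laws, which is a negligible change. Given these counts, those on the tree are independent Poisson variables conditioned on their parities.

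Such a variable can be coupled with an unconditioned one so that they differ by at most $1$. Indeed, in likelihood ratio order it lies between the unconditioned variable rounded down and rounded up to the required parity.

Thus, outside a negligible event, $\mathcal W^+$ differs by at most one excursion per tree edge from a process $\mathcal P$ which, given $u$, is Poisson with intensity $\frac12\sum u_iu_j\nu_{ij}$. Orientations are ignored here.

Say that a family *fails* if it misses some vertex of $V_0$. Given $u$, the counts and the common excursions, the additional ones visit a specified vertex with probability at most $C\nu(x)/\kappa=o(1)$. Apply this to a vertex missed by the common part. We find, up to negligible errors,
$$\mathbf P(\mathcal P\text{ fails}\mid u)=(1+o(1))\,\mathbf P(\mathcal W^+\text{ fails}\mid u).\tag{3.6}$$
Likewise, the excursions of the soup visit a specified vertex with probability at most $C\Sigma^2\nu(x)=o(1)$. So
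$$\mathbf P(\mathcal W^+\text{ fails}\mid\text{the walk})=(1-o(1))\mathbf 1\{\mathcal W\text{ fails}\}.\tag{3.7}$$

*Step 5: integration over $a$.* Let $\mathbf M$ be the integral of the above laws over $a\in[b_0/2,2b_0]$ with respect to Lebesgue measure. Put $\hat u=\sum\varpi_iu_i$ and $I=[b,b+\delta/v]$. Up to errors $O(n^{-50})$, on $\{\hat u\in I\}$ the variable $\hat u$ is Lebesgue distributed and independent of $u-\hat u$. By (3.3), after averaging over the hubs,
$$\mathbf M(\hat u\in I,\ \mathcal P\text{ fails})\text{ lies between the two values }\int_I\Psi(b'\pm o(1/v))\,db'\mp O(n^{-50}).\tag{3.8}$$
By (3.6) we may replace $\mathcal P$ by $\mathcal W^+$.

Next we replace $\{\hat u\in I\}$ by $\{\sqrt{2T}\in I\}$. With norms in $L^2(\varpi)$,
$$\hat u^2+\|u-\hat u\|^2=\|u\|^2=2T+\|\psi\|^2.\tag{3.9}$$
Each of the two events differs from $\{\|u\|\in I\}$ by a set of $\mathbf M$-measure $O(\Sigma^2/b_0)=o(1/v)$. For the first event, condition on $u-\hat u$. For the second, condition on $\psi$ and use (3.5) and $dL_o=a\,da$.

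Now (3.7) allows us to replace $\mathcal W^+$ by $\mathcal W$. On $\{\sqrt{2T}\in I\}$ we have $a\sim b$, up to negligible errors. So (3.5) gives
$$\mathbf M(\sqrt{2T}\in I,\ E)=|I|\,(\mathbf P(E)+o(1))$$
for every event $E$ of the walk that does not depend on $a$. With (3.4) and (3.8), this proves (P3) with $\tau$ replaced by the time $\tau'$ needed to cover $V_0$ after a step labelled $o$.

To return to $\tau$, start the walk in stationarity. The walk is independent of the hubs, so its last vertex lies in $V_0$ with probability $1-O(1/R)$. The initial segment, up to the end of the first step labelled $o$, has length $o(H)$. It visits any given vertex with probability $o(1)$, since $\mathbf P(T_x\le t)\le2t/\int_0^tq_{t'}(x,x)\,dt'$. The set it visits in $V_0$ is independent of the later walk. So, with probability $1-o(1)$, it misses the vertex of $V_0$ that the later walk visits last. This completes the proof of (P3).

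For (P4), use (3.8) and (3.6) with an interval $I$ of length $1/v$ just below $b=b_0+y/v$. If $\hat u\in I$ and $\mathcal W^+$ fails, then (3.9) and (3.4) show that $\Gamma$ is uncovered at time $(b^2-\|\psi\|^2)/2-O(H)$. Jensen's inequality gives $\mathbf P(\|\psi\|^2>t)\le2e^{-ct/\Sigma^2}$. Taking $t=y\Sigma\sqrt H=o(yH)$, we get
$$\Psi(b)\le C\log n\,\Big(\mathbf P\big(\tau>H(\log n+y-o(y))\big)+e^{-2y}\Big).$$
Now apply (2.2), noting that $t_{\rm rel}\log n/H\le C\epsilon\log n=o(Y)$. ∎

## 4. The right tail

In Sections 4–6 we assume $\gamma>0$. Rescale lengths so that $w=10$, and measure heights in units of $(|\mathbb T|/\pi)^{1/2}$, computed before rescaling. Then $h$ has a $\log(1/|z|)$ singularity, and
$$v=\gamma_n,\qquad b_0\asymp\log n,\qquad \ell=o(\log n),\qquad r\le e^{-K/2}.$$

Fix a smooth, radial, positive definite function $\mathsf k:\mathbb R^2\to[0,1]$, supported in the unit disc, with $\mathsf k(0)=1$. Let $(h_t)_{t\ge0}$ be Gaussian fields on $\mathbb T$ with independent increments in $t$ and covariance $\int_0^t\mathsf k(e^uz)\,du$. Since $\int_{\mathbb R}e^{-2u}\hat{\mathsf k}(e^{-u}\xi)\,du=2\pi/|\xi|^2$, we can write
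$$h+\mathsf N=h^\circ+h_\infty .\tag{4.1}$$
Here $\mathsf N$ is a Gaussian constant of bounded variance, independent of $h$. The field $h^\circ$ is smooth, stationary and independent of $(h_t)$, with $\max|h^\circ|=O(\sqrt\ell)$.

We use the following standard consequence of the smoothness of $\mathsf k$. For $i\le k$, the oscillation of $h_i$ on $B(z,Ce^{-i})$ has Gaussian tails, uniformly in $i$ and $k$. This remains true after conditioning on a value of $h_k(z)$ of size $O(k)$. The same holds for $h_k-h_j$ on $B(z,Ce^{-k})$ when $j\le k/2$.

Write $\xi^k_x=\xi_x(h_\infty-h_k)$, and for $U\subset\mathbb T$ let $\xi^k(U)=\max_{\Phi x\in U}\xi_x^k$. Let $S=B(0,1)$. For a level $m$, put
$$F(y)=\mathbf P(\xi^0(S)>m+y),\qquad Z_k=\xi^k(B(0,e^{-k}))-m,\qquad N_k(y)=e^{2k}\mathbf P(h_k(0)+Z_k>y).$$
The next lemma says that the first moment $N_k$ gives the tail up to powers of $k$.

**Lemma 4.1.** *There are $k_0,C$ such that for all $m,y$ and $k_0\le k\le K/2$,*
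$$\min\big(3/4,\ k^{-C}N_k(y)-e^{-20k}\big)\le F(y)\le CN_k(y)+e^{-20k}.$$

**Proof of Lemma 4.1:** All balls below have radius $e^{-k}$ and centres in the translation group of Lemma 2.1(a). By (P2),
$$\mathbf P(Z_k>a-t)\le e^{3t}\,\mathbf P(Z_k>a),\qquad t\ge0.\tag{4.2}$$

Cover $S$ by $O(e^{2k})$ balls. On the ball centred at $z$, (P1) bounds $\xi^0-m$ by $h_k(z)$, plus the oscillation of $h_k$ on the doubled ball, plus an independent copy of $Z_k$. Discard the event $|h_k(z)|>10k$, and remove the oscillation using (4.2). This proves the upper bound.

For the lower bound, let $j=\lceil2\log k\rceil$ and $y'=y+(C_1+1)j$. Here $C_1$ is chosen so that $\min_{B(0,2)}h_j\ge-C_1j$ with probability at least $0.9$. By (4.2),
$$N_k(y)\le k^Ce^{2k}\,\mathbf P\big((h_k-h_j)(0)+Z_k>y'\big).$$
Splitting according to the Gaussian value, we find $\alpha\in[0,11]$ such that, with $p=\mathbf P(Z_k>y'-\alpha(k-j))$,
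$$\mu:=e^{2k-\alpha^2(k-j)/2}\,p\ \ge\ k^{-C}N_k(y)-e^{-20k}.$$

Take $\asymp e^{2k}$ balls inside $S$ whose centres $z$ are $10e^{-k}$-separated. Let $E_z$ be the event that all of the following hold:

- $(h_t-h_j)(z)\le\alpha(t-j)+2$ for $j\le t\le k$;
- $(h_k-h_j)(z)-\alpha(k-j)\in[0,1]$;
- $h_k-h_j$ oscillates by at most $\log k$ on the doubled ball;
- $\xi^k(B(z,e^{-k}))-m>y'-\alpha(k-j)$.

By the reflection principle for the Brownian bridge, the number $Q$ of events that occur satisfies $\mathbf EQ\ge ck^{-3/2}\mu$.

Events with $|z-z'|\ge5e^{-j}$ are independent. If $|z-z'|\ge5e^{-i}$ with $j\le i\le k$, then the increment $(h_k-h_i)(z')$ and the last condition at $z'$ are independent of $E_z$. On $E_{z'}$ this increment is at least $\alpha(k-i)-2$. Therefore
$$\frac{\operatorname{Var}Q}{\mathbf EQ}\le1+C\sum_{i=j}^ke^{(2-\alpha^2/2)(k-i)}p\le Ck(1+e^{-2j}\mu).$$
The second moment inequality gives $\mathbf P(Q>0)\ge\min(0.9,k^{-3}\mu)$ for large $k$. Since $Q$ is independent of $h_j$, the lower bound follows from (P1). ∎

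**Lemma 4.2.** *Let $m$ be the smallest median of $\xi^0(S)$. Then $m=b_0+O(Y)$, and there are $\gamma'_n\to\gamma$ such that*
$$F(y)\le y^Ce^{-\gamma_n'y},\qquad 2\le y\le Y.\tag{4.3}$$

**Proof of Lemma 4.2:** We first prove (4.3) for any level $m\ge(1-4\epsilon)b_0$ with $F(0)\le1/2$. Put
$$I(y)=-\log(F(y)+e^{-3y}),\qquad \tilde N_k(y)=N_k(y)+e^{-3y}.$$
By Lemma 4.1, $-\log\tilde N_k(y)=I(y)+O(\log k)$ for $0\le y\le2k$. Now
$$e^{y^2/2k}N_k(y)=\frac{e^{2k}}{\sqrt{2\pi k}}\int e^{-ay/k}e^{-a^2/2k}\,\mathbf P(Z_k>-a)\,da$$
is log-convex in $y$, and hence so is $e^{y^2/2k}\tilde N_k(y)$. Comparing the values at $0$, $y$ and $2y$ gives
$$2I(y)\ge I(2y)-y^2/k-C\log k .$$
Take $k=\lfloor\min(y^2,K/2)\rfloor$. For $y_0\le y\le Y$, with $y_0$ a constant, we obtain
$$\frac{I(y)}y\ge\frac{I(2y)}{2y}-C\Big(\frac{\log y}y+\frac yK\Big).\tag{4.4}$$

On the other hand, (4.1) and (P1) give
$$F(y)\le2\Psi(m+y-2\log^{0.6}n)+n^{-1}.$$
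Since $m\ge b_0-o(Y)$, (P4) yields $I(y)\ge(\gamma-o(1))y$ on $[Y,2Y]$. Iterate (4.4) until the argument reaches this interval. The errors sum to $O(y^{-1}\log y+Y/K)$, and $Y/K\to0$. This proves (4.3) for such levels $m$.

The same use of (P4) shows that the median is at most $b_0+Y$. For a lower bound, note that $\mathbb T$ is covered by $O(\log n)$ translates of $S$. By (P3) and the choice of $\epsilon$,
$$\mathbf P\big(\xi^0(S)>(1-3\epsilon)b_0\big)\ge c/\log n .$$
If the median were below $(1-4\epsilon)b_0$, this would contradict (4.3) for $m=(1-4\epsilon)b_0$ and $y=\epsilon b_0$. ∎

## 5. Proof of the limit law for two-dimensional graphs

Suppose that $\ell/w$ is bounded. Then $H\asymp D^2\log n$ by Lemma 2.2, so indeed $D^2=o(H)$ and $\gamma>0$. Let the rescaled tori converge to $\mathbb T_\infty$, and identify them with it by linear maps tending to the identity. Let $m$ be as in Lemma 4.2.

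The upper semicontinuous functions $\mathbb T_\infty\to[-\infty,\infty]$ form a compact metrizable space under convergence of hypographs. Along a subsequence, the functions $z\mapsto\xi^0(\{z\})-m$ therefore converge in law, jointly with $(h_t)$, to a function $\zeta$. Write
$$\zeta(U)=\sup_U\zeta,\qquad \zeta^k=\zeta-h_k,\qquad \mathcal F_k=\sigma(h_t:t\le k),\qquad \mathcal F=\mathcal F_\infty .$$

By (P1), the pair $(\zeta,(h_t))$ is stationary. The function $\zeta^k$, together with the increments after time $k$, is independent of $\mathcal F_k$, and $\zeta^k$ has range of dependence $e^{-k}$. By Lemma 4.2, $\sup\zeta<\infty$ almost surely, and $\sup\zeta\ge0$ with probability at least $1/2$.

Conditioning on $\mathcal F_k$ and letting $k\to\infty$ shows that the suprema of $\zeta$ over disjoint open sets are independent given $\mathcal F$. In the same way, (P2) gives, for open $U$,
$$\mathbf P(\zeta(U)>y+t\mid\mathcal F)\ge e^{-\gamma t}\,\mathbf P(\zeta(U)>y\mid\mathcal F),\qquad t\ge0.\tag{5.1}$$
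We also have
$$\mathbf P\big(\zeta^k(B(0,e^{-k}))>-a\big)\le k^Ce^{\gamma a-\gamma^2k/2-2k},\qquad a\ge0,\ k\ge k_0.\tag{5.2}$$
For $a\le\gamma k$ this follows from Lemmas 4.1 and 4.2, because
$$\mathbf P(Z_k>-a)\,\mathbf P(h_k(0)\ge\gamma k)\le e^{-2k}N_k(\gamma k-a).$$
For larger $a$ it then follows from (P2).

Partition $\mathbb T_\infty$ into dyadic parallelograms of diameter in $[e^{-k}/2,e^{-k})$, called $k$-*cells*. Call a $k$-cell with centre $z$ *typical* if $|h_k-\gamma k|\le k^{0.6}$ on it and $h_k$ oscillates by at most $\log k$ on $B(z,2e^{-k})$.

Apply (5.2) given $\mathcal F_k$, and tilt by $e^{\gamma h_k(z)-\gamma^2k/2}$. Under the tilt, $h_k(z)$ has mean $\gamma k$ and the oscillation still has Gaussian tails. For fixed $y$, the expected number of atypical $k$-cells on which $\zeta$ exceeds $y$ is therefore $O(k^Ce^{-c\log^2k})$. By Borel–Cantelli, almost surely
$$\text{every point with }\zeta>-\infty\text{ lies in a typical $k$-cell for all large }k.\tag{5.3}$$

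**Lemma 5.1.** *There is a finite, nonatomic, $\mathcal F$-measurable random measure $\Lambda$ such that, for open $U$ and continuous $f$,*
$$\mathbf P(\zeta+f\le y\text{ on }U\mid\mathcal F)=\exp\Big(-e^{-\gamma y}\int_Ue^{\gamma f}d\Lambda\Big).$$

**Proof of Lemma 5.1:** Let $\mathcal N^y$ be the counting measure of $\{\zeta>y\}$, and let $\Lambda^y=\mathbf E[\mathcal N^y\mid\mathcal F]$. For disjoint open sets $U_i$ and $y'>y$, conditional independence and (5.1) give
$$\sum_i\mathbf P(\zeta(U_i)>y\mid\mathcal F)\le-e^{\gamma(y'-y)}\log\mathbf P(\sup\zeta\le y'\mid\mathcal F).$$
Almost surely the right side is finite for some $y'$. Slightly enlarged $k$-cells split into boundedly many disjoint families, so Fatou's lemma shows that $\Lambda^y$ is finite. By stationarity, $\mathcal N^y$ does not charge cell boundaries. Summing (5.1) over cells and refining gives
$$\Lambda^{y+t}\ge e^{-\gamma t}\Lambda^y .$$

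For the reverse inequality, fix $j$, a cell $U$, and a bounded $\mathcal F_j$-measurable $G_1\ge0$. Put $G=G_1\exp(-\Lambda^y(\mathbb T_\infty))$. For a $k$-cell $Q\subset U$ with centre $z$, let $\Delta_Q=(h_k-h_j)(z)/(k-j)$.

Tilting by $t\Delta_Q$ leaves $\mathcal F_j$ unchanged and adds to $\zeta$ the function
$$\frac t{k-j}\int_j^k\mathsf k(e^u(\cdot-z))\,du,$$
which takes values in $[0,t]$. This shift increases $\Lambda^y$, and so decreases $G$. The Cameron–Martin formula yields
$$\mathbf E\Big[G\,e^{t\Delta_Q-t^2/(2(k-j))};\ \zeta(Q)>y+t\Big]\le\mathbf E[G;\ \zeta(Q)>y].$$
Sum over $Q$ and let $k\to\infty$. By (5.3), $\Delta_Q\to\gamma$ at every point counted by $\mathcal N^{y+t}$. Fatou's lemma gives
$$e^{\gamma t}\,\mathbf E[G\Lambda^{y+t}(U)]\le\mathbf E[G\Lambda^y(U)]<\infty .$$
Since $j$ and $G_1$ are arbitrary, $\Lambda^y=e^{-\gamma y}\Lambda$ with $\Lambda=\Lambda^0$.

We have $\Lambda^y(\{z\})\le1$ for every $y$, so $\Lambda$ has no atoms. Given $\mathcal F$, the simple point process $\mathcal N^y$ has independent increments and no fixed atoms, and is therefore Poisson. Approximating $f$ by functions constant on cells finishes the proof. ∎

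Define
$$M=\lim_{t\to\infty}e^{\gamma h_t-\gamma^2t/2}dz\quad(\gamma<2),\qquad M=\lim_{t\to\infty}(2t-h_t)e^{2h_t-2t}dz\quad(\gamma=2).$$
We use the following known facts [18, 27]. These limits exist almost surely and are finite nonzero measures. Almost surely $\min_z(2t-h_t(z))\to\infty$ and $\int e^{2h_t-2t}dz\to0$. Finally, up to a deterministic factor, $e^{\gamma h^\circ}M$ is the chaos of $h^\circ+h_\infty$.

The next lemma is proved in Section 6.

**Lemma 5.2.** *There is a constant $c\in(0,\infty)$ such that $\Lambda=cM$ almost surely.*

By (4.1) and (P1), $\xi_V(h)+\mathsf N-m\Rightarrow\sup(\zeta+h^\circ)$. By Lemmas 5.1 and 5.2, this limit has the law of
$$\gamma^{-1}\big(\mathsf G+\log M_\gamma(\mathbb T_\infty)\big)+\mathsf N+\text{constant}.$$
On both sides $\mathsf N$ is an independent Gaussian summand, so it cancels from the characteristic functions. Property (P3) now gives the limit law of $v(\sqrt{2\tau}-m)$. In the original units $m\sim b_0=vH$, so
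$$(\tau-m^2/2)/H=v(\sqrt{2\tau}-m)+o(1).$$
This proves (ii).

For later use, Lemma 2.3 shows that whenever $D^2=o(H)$ and $\gamma>0$,
$$(\sigma/H)^2\sim2\pi\gamma^2\,\ell/w.\tag{5.4}$$

## 6. Identification of the chaos

No moment of $\Lambda$ is known to be finite, and for $\gamma=2$ its mean is in fact infinite. The proof shows that a suitable restriction of $\Lambda$ is integrable, and then computes its conditional expectations.

**Proof of Lemma 5.2:** Put $\Lambda_k=e^{-\gamma h_k}\Lambda$. By Lemma 5.1,
$$e^{-\Lambda_k(U)}=\lim_{t\to\infty}\mathbf P(\zeta^k(U)\le0\mid\mathcal F_t).$$
Hence the restriction of $\Lambda_k$ to an open set $U$ is a function of $(h_t-h_k)_{t\ge k}$ on $U$. From (5.2), with $a=2k-k^{1/10}/2$,
$$\mathbf P\Big(\Lambda_k(B(0,e^{-k}))>e^{-\gamma(2k-k^{1/10}/2)}\Big)\le k^Ce^{-\gamma k^{1/10}/2}.\tag{6.1}$$
By (5.3), $\Lambda$-almost every point lies in a typical $k$-cell for all large $k$.

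Let $\mathbf Q$ be the measure $\Lambda(dz)\,d\mathbf P$. Under $\mathbf Q$, given $z$ and the increments after time $k$, the process $(h_t)_{t\le k}$ has the law $\hat{\mathbf P}_z$ obtained by tilting with $e^{\gamma h_k(z)-\gamma^2k/2}$.

Fix $A\ge1$ and put $B_t(z)=A+2t-h_t(z)$. Under $\hat{\mathbf P}_z$ this is a Brownian motion with drift $2-\gamma$. Let
$$\mathcal B_k=\{z:B_t(z)>0\text{ for all }t\le k\},\qquad\mathcal B=\bigcap_k\mathcal B_k .$$
Let $\mathcal G_k$ be the set of $z\in\mathcal B_k$ such that
$$B_k(z)\ge k^{1/3},\qquad|B_k(z)-(2-\gamma)k|\le2k^{0.6},\qquad e^{\gamma h_k(z)}\Lambda_k(B(z,e^{-k}))\le1 .$$
The last condition implies $\Lambda(\mathcal G_k\cap Q)\le1$ for every $k$-cell $Q$.

*Step 1: $\Lambda(\mathcal G_k\triangle\mathcal B)\to0$ in probability.* The event $E=\{\Lambda(\mathbb T_\infty)\le R\}$ has finite $\mathbf Q$-measure. Let $E_k\subset E$ be the event that, in addition, $z\in\mathcal B_k$ and the $k$-cell of $z$ is typical.

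Subtract $k^{-2/3}\int_0^{t\wedge k}\mathsf k(e^u(\cdot-z))\,du$ from each $h_t$. This decreases $\Lambda$ and raises $B_k(z)$ by $k^{1/3}$. For large $k$ it therefore maps $E_k$ into $E\cap\{z\in\mathcal G_k\}$. Its Cameron–Martin density under $\hat{\mathbf P}_z$ is $\exp(O(k^{0.6-2/3}))$ on $E_k$. Hence
$$\mathbf Q(E,\ z\in\mathcal G_k)\ge(1-o(1))\,\mathbf Q(E_k)\longrightarrow\mathbf Q(E,\ z\in\mathcal B).$$
Since $\mathcal G_k\subset\mathcal B_k\downarrow\mathcal B$ and $R$ is arbitrary, the claim follows.

*Step 2: the variables $\Lambda(\mathcal G_k)$ are uniformly integrable.* Colour the $k$-cells with boundedly many colours, so that cells of one colour are $10e^{-k}$ apart. Let $\Lambda'$ be the restriction of $\Lambda$ to the points of $\mathcal G_k$ of one colour, and let $J$ be its mass.

It suffices to show that $J$ is tight, uniformly in $k$, under the probability measure proportional to $\Lambda'(dz)\,d\mathbf P$. Indeed, tightness says that $\mathbf E[J;J>R]\le\delta\,\mathbf EJ$ for some $R=R(\delta)$. This first bounds $\mathbf EJ$ and then gives uniform integrability.

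Under this measure, condition on $z$, on $x=B_k(z)$, and on the increments after time $k$ within $2e^{-k}$ of the cell of $z$. Then $(h_t)_{t\le k}$ has the law $\mathbf P(\,\cdot\mid B_k(z)=x,\ z\in\mathcal B_k)$. The later increments near the union $U$ of the other cells of that colour are independent of it and keep their original law.

For $1\le i\le k$, let $U_i$ be the part of $U$ at distance in $[2e^{-i},2e^{1-i})$ from $z$, and let $U_0$ be the rest of $U$. We claim that, with probability tending to one as $i_0\to\infty$ uniformly in $k$, the following hold for all $i_0\le i\le k$:

1. $B_i(z)\ge i^{1/10}$;
2. $h_i$ oscillates by at most $i^{1/20}$ on $B(z,2e^{1-i})$;
3. $\Lambda_i(U_i)\le Ce^{-\gamma(2i-i^{1/10}/2)}$.

For (1), $B(z)$ is a three-dimensional Bessel bridge. It dominates the norm of a Brownian bridge in $\mathbb R^3$ from $0$ to a point of norm $x\ge k^{1/3}$. The failure probability is at most $Ci^{-1.2}$ for each $i\le k/2$. Its sum over $i>k/2$ is at most $Ck^{0.3}/x\to0$.

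For (2), recall that a bridge of duration $t$ from $a>0$ to $x$ stays positive with probability $1-e^{-2ax/t}$. Hence conditioning on $z\in\mathcal B_k$ changes the bridge law on $\mathcal F_i$ by a density at most $C(i+|B_i(z)|)$. The Gaussian tails of the oscillation then give summable failure probabilities.

For (3), the variable $\Lambda_i(U_i)$ is independent of the path $B(z)$ and of the other conditioning. It therefore has its original law, and (6.1) applies.

On these events $\Lambda(U_i)\le Ce^{-\gamma i^{1/10}/4}$, which is summable. The terms with $i<i_0$ are tight, by the same density bound and the same independence. The cell of $z$ contributes at most $1$. This proves Step 2.

*Step 3: conditional expectations.* Put $\varphi(x)=\int_0^xe^{-2(2-\gamma)u}du$, and fix $j$. Given $B_k(z)=x$ and $z\in\mathcal B_k$, the law on $\mathcal F_j$ has density
$$\mathbf 1\{z\in\mathcal B_j\}\,\frac{p_{k-j}(B_j,x)\,\big(1-e^{-2B_jx/(k-j)}\big)}{p_k(A,x)\,\big(1-e^{-2Ax/k}\big)}$$
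with respect to $\hat{\mathbf P}_z$. Here $p$ is the transition density of Brownian motion with drift $2-\gamma$.

As $k\to\infty$ with $x/k\to2-\gamma$, this converges to the probability density $\mathbf 1\{z\in\mathcal B_j\}\varphi(B_j)/\varphi(A)$. By Scheffé's lemma the convergence holds in $L^1$, uniformly over the values of $x$ allowed in $\mathcal G_k$.

By stationarity, $z$ is uniform under $\mathbf Q$ restricted to $\{z\in\mathcal G_k\}$. Steps 1 and 2 now give, for every cell $U$,
$$\mathbf E[\Lambda(U\cap\mathcal B)\mid\mathcal F_j]=c(A)\int_{U\cap\mathcal B_j}\varphi(B_j(z))\,e^{\gamma h_j(z)-\gamma^2j/2}\,dz,$$
with $c(A)<\infty$ independent of $j$ and $U$.

Let $j\to\infty$. On the event $\{\mathcal B=\mathbb T_\infty\}$, the facts quoted before Lemma 5.2 show that $\Lambda$ is a deterministic multiple of $M$. These events increase to an almost sure event as $A\to\infty$, so the multiple does not depend on $A$. It is positive because $\mathbf P(\sup\zeta\ge0)\ge1/2$. ∎

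## 7. Proof of the limit laws for short cylinders

Here $D^2=o(H)$ and $w/\ell\to0$.

### 7.1. The case $\gamma>0$

Use the units of Section 4, in which $\ell\to\infty$. The torus is covered by $O(\ell)$ translates of $S$, so Lemma 4.2 gives $\xi^0(\mathbb T)\le m+o(\sqrt\ell)$.

For any fixed arc $J$, the band $\Theta^{-1}J$ contains a diverging number of translates of $S$ with independent maxima. Thus $\xi^0(\Theta^{-1}J)\ge m$ with probability tending to one.

The field $h^\circ$ is close to the bridge. Returning to the original units, (4.1), (P1) and (P3) give
$$\frac{\sqrt{2\tau}-m}{\sqrt2\,\ell}\Rightarrow\max W.\tag{7.1}$$
Whenever (7.1) holds with $t_{\rm cov}/H\to\infty$, we have $m\sim\sqrt{2t_{\rm cov}}$ by (2.1), and hence $\sqrt2\,\ell m\sim\sigma$. Squaring gives (iv). In the present case $\sigma/H\to\infty$, by (5.4).

### 7.2. The case $\gamma=0$

We work in the original units. By Lemma 2.2, $H\asymp n$. Choose a length $a$ with
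$$w+D/\log^2n\ \ll\ a\ \ll\ H/(D\log n).$$
Then $a=o(D)$ and $v^2Da\to0$.

As in (4.1), write $h+\mathsf N=h'+h''$, where the covariance of $h''$ is the periodization of $\frac{|\mathbb T|}\pi\int_0^\infty\mathsf k(e^uz/a)\,du$. Then $v\mathsf N\to0$. The field $h'$ is close to the bridge, and its oscillation on balls of radius $r$ is uniformly $o(1/v)$. The field $h''$ has range $a$, and
$$0\le v^2\operatorname{Cov}(h''(z),h''(z'))\le o(1)\Big(1+\log_+\frac w{|z-z'|}\Big).\tag{7.2}$$
Outside a negligible event, $h''$ satisfies the hypothesis of (P5).

Put $\xi''_x=\xi_x(h'')$. By (P5) and (P2) there is $m=(1+O(\epsilon^{2/5}))b_0$ with $\sum_x\mathbf P(\xi''_x>m)=1$. By invariance under $G_0$, each term is $O(1/n)$.

**Lemma 7.1.** *The points $(\Theta x,v(\xi''_x-m))$ converge in law, on $(\mathbb R/\mathbb Z)\times(-\infty,\infty]$, to a Poisson process of intensity $dz\,e^{-y}dy$.*

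**Proof of Lemma 7.1:** The intensities converge, by (P5) and Lemma 2.1(a). The range of dependence is at most $2a=o(D)$. By the Chen–Stein theorem [3], it suffices to show, for fixed $y$ and $b=m+y/v$, that
$$\sum_{x\ne x',\ |\Phi x-\Phi x'|\le2a}\mathbf P(\xi''_x>b,\ \xi''_{x'}>b)\to0 .$$

First suppose $|\Phi x-\Phi x'|>4r$. Given $h''$, the two events are independent. By (P1) and (P2), the logarithms of their conditional probabilities $F_1,F_2$ are $2v$-Lipschitz in the supremum norm of the averaged field on the two balls.

Multiply the cross-covariance of these two restrictions by $t\in[0,1]$, and differentiate in $t$. If the cross-covariance is bounded by $\varkappa$, Gaussian integration by parts gives $\frac d{dt}\mathbf EF_1F_2\le4v^2\varkappa\,\mathbf EF_1F_2$. By (7.2),
$$\mathbf EF_1F_2\le Cn^{-2}\big(1+w/|\Phi x-\Phi x'|\big)^{1/2}.$$
These pairs contribute $O(a/D)$.

For each $x$ there remain at most $Cnr/D\le ne^{-K/2}$ vertices $x'$. By Markov's inequality, $\int_0^{\log^2n}q_t(x,x')\,dt\le n/\log n$ for all but $\log^3n$ of them. For the nonexceptional ones, Lemma 2.2 gives $g(x,x')\le C\epsilon H$. By (P5) they contribute at most $e^{-K/2}n^{O(\epsilon^{1/3})}\to0$.

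For the exceptional ones, $g(x,x')\le H-n/2\le(1-c)H$. By (P5) they contribute $O(n^{-c}\log^3n)$. ∎

By (P1), $\xi_V(h)=\max_x(\xi''_x+h'(\Phi x))+o(1/v)$. In particular, (P3) and (2.1) give $t_{\rm cov}\sim H\log n$. Hence $\beta_n:=\sqrt2\,\ell v\sim\sigma/H$. This is bounded below, because $H\le CD^2\log n$.

If $\beta_n\to\beta<\infty$, then $v(\xi_V(h)-m)$ converges to $\max_i(y_i+\beta W(z_i))$, where $(z_i,y_i)$ are the Poisson points of Lemma 7.1. This has the law of $\mathsf G+\log\int e^{\beta W}$, and (P3) gives (iii).

If $\beta_n\to\infty$, Lemma 7.1 shows that the maximum of $\xi''$ over each fixed arc is $m+o(D)$. This gives (7.1), and hence (iv).

## 8. Proof of the limit laws for long cylinders

It remains to treat $D^2\asymp H$. Then $w=O(D/\log n)$ by Lemma 2.2. Let $L_x(t)$ be $n$ times the time spent at $x$ up to time $t$.

We use the signed form of the second Ray–Knight theorem [22, 23]. Start the walk at $o$, and stop it at the time $t(a)$ when $L_o=a^2/2$. There is a coupling in which
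$$L+\tfrac12\psi^2=\tfrac12u^2,\qquad u_x>0\text{ at every visited }x.\tag{8.1}$$
Here $\psi$ is independent of the walk, and both $\psi$ and $u-a$ have the law of $\phi-\phi_o$.

Put $t_0=D^2/\log n$. Up to a constant of size $o(D)$, the field $\phi$ is the sum of independent fields $\phi'$ and $\phi''$ with covariances
$$\int_{t_0}^\infty(q_t-1)\,dt\qquad\text{and}\qquad\int_0^{t_0}q_t\,dt .$$
By Lemma 2.1(c), the first is within $O(D^{3/2})$ of its counterpart on $\mathbb T$. Since there are only $n$ vertices, Dudley's bound again shows that $\phi'$ is close to the bridge.

### 8.1. The case $t_{\rm cov}/D^2\to\infty$

Here $\sigma/H\to\infty$. Let $m=\mathbf E\max\phi''$. By (2.1), $m/D\to\infty$.

**Lemma 8.1.** *For every fixed arc $J$, $\max_{\Theta x\in J}\phi''_x=m+o(D)$.*

**Proof of Lemma 8.1:** We use Chatterjee's hypercontractive argument [12]. Let $I_t$ be the location of the maximum of $\phi''$ under the stationary Ornstein–Uhlenbeck dynamics. Then
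$$\operatorname{Var}\max\phi''=\int_0^\infty e^{-t}\,\mathbf E\big[\operatorname{Cov}_{\phi''}(I_0,I_t)\big]dt,\qquad\mathbf P(I_0,I_t\in U)\le\mathbf P(I_0\in U)^{2/(1+e^{-t})}.$$
By transitivity $I_0$ is uniform. Covering the circle by overlapping arcs gives
$$\mathbf P(|\Theta I_0-\Theta I_t|\le\delta)\le C\delta^{2/(1+e^{-t})-1}.$$
The covariance is $O(D^2)$ everywhere. By Lemma 2.1 it is $o(D^2)$ when $|\Theta x-\Theta y|>\delta$. Thus $\operatorname{Var}\max\phi''=o(D^2)$.

The covariances are nonnegative, so decreasing events are positively correlated [26]. Cover $V$ by a bounded number $k$ of $G_0$-translates of $\Theta^{-1}J$. Then
$$\mathbf P\Big(\max_{\Theta x\in J}\phi''_x\le m-\delta D\Big)^k\le\mathbf P(\max\phi''\le m-\delta D)\to0 .\qquad∎$$

Divide the circle into $k$ equal arcs, with $k\to\infty$ sufficiently slowly. Write $\langle\cdot\rangle_j$ for the average over the vertices above the $j$th arc, and $\langle\cdot\rangle$ for the average over $V$. The arc averages of $\phi''$ are $o(D)$. By Lemma 8.1 and symmetry, the field $u$ in (8.1) satisfies
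$$\min u=\min_j\langle u\rangle_j-m+o(D),\qquad\frac{\langle u\rangle-\min_j\langle u\rangle_j}{\sqrt2\,\ell}\Rightarrow\max W.\tag{8.2}$$

Let $\Xi(a)=\min_j\sqrt{2\langle L(t(a))\rangle_j}$. For $a=m+O(D)$, averaging (8.1) gives $2\langle L\rangle_j=\langle u\rangle_j^2+O(D^2)$. Therefore
$$\Xi(a)=\min_j\langle u\rangle_j+o(D),\qquad\sqrt{2t(a)}=\langle u\rangle+o(D).\tag{8.3}$$

If $\tau\le t(a)$, then $\min u>0$, so $\Xi(a)\ge m-o(D)$. If $\tau>t(a)$, choose an unvisited $x$. Given the walk, $|u_x|=|\psi_x|\le\delta D$ with probability at least $c\delta$. Hence, by (8.2) and (8.3),
$$c\delta\,\mathbf P\big(\tau>t(a),\ \Xi(a)>m+2\delta D\big)\le\mathbf P\big(\min u\le\delta D,\ \Xi(a)>m+2\delta D\big)\to0 .$$

Between two values $a<a'$ of the form $m+O(D)$, the increments of $\langle L\rangle_j$ and of $t$ have mean $(a'^2-a^2)/2$ and variance $O(mD^3)=o(m^2D^2)$. So, up to $o(D)$, neither $\Xi(a)-a$ nor $\sqrt{2t(a)}-a$ depends on $a$.

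Apply these statements on a finite grid of values of $(a-m)/D$, and then refine and widen the grid. We obtain
$$\sqrt{2\tau}=m+\sqrt{2t(m)}-\Xi(m)+o(D).$$
With (8.2) and (8.3), this gives (7.1), and hence (iv).

### 8.2. The case $t_{\rm cov}=O(D^2)$

By (2.1), $\mathbf E\max\phi=O(D)$. Sudakov's minoration and transitivity show that $\{y:H-g(x,y)\le\delta D^2\}$ has at least $c(\delta)n$ elements. One of them satisfies $\int_0^{t_0}q_t(x,y)\,dt\le t_0/c(\delta)$. Since
$$\int_0^{t_0}\big(q_t(x,x)-q_t(x,y)\big)dt\le H-g(x,y),$$
we get $\operatorname{Var}\phi''_x=o(D^2)$. Thus
$$\operatorname{Var}(\phi_x-\phi_y)\le CD^2|\Theta x-\Theta y|+o(D^2).$$

Start the walk in stationarity. By Lemma 2.1, $\Theta X_{\ell^2t}$ converges to Brownian motion on the circle. For any probability measure $\mu$ on $V$, the spectral theorem gives
$$\mathbf E\big(L_x(t)-\langle L(t),\mu\rangle\big)^2\le2t\operatorname{Var}(\phi_x-\langle\phi,\mu\rangle).$$
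Take $\mu$ uniform above short arcs. It follows that, for finitely many $x_j$ with $\Theta x_j\to z_j$, the processes $L_{x_j}(\ell^2t)/\ell^2$ converge jointly to $\mathsf L_t(z_j)$. By monotonicity the convergence is locally uniform.

Fix $k$, and choose $x_1,\dots,x_k$ in one $G_0$-orbit with $\Theta x_j\to j/k$. Put
$$U_j=\{y:|\Theta y-\Theta x_j|\le1/k\},\qquad m_k=\mathbf E\max_{U_j}\phi,\qquad s_k=CD/\sqrt k .$$
Let $a_j^2/2$ be the value of $L_{x_j}$ when $U_j$ is first covered. For the walk started at $x_j$, (8.1) gives
$$\mathbf P(a_j\le a)\le\mathbf P\big(\min_{U_j}u>0\big),\qquad\mathbf P(a_j>a)\le2\,\mathbf P\big(\min_{U_j}u\le s_k\big).$$
Starting elsewhere can only decrease $a_j^2/2$ stochastically. The decrease is at most the local time collected at $x_j$ on the way from $x_j$ to the point of entrance into $U_j$. That local time is exponential with mean at most $s_k^2$. By Gaussian concentration, with probability at least $1-1/k$,
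$$|a_j-m_k|\le Cs_k\sqrt{\log k}\qquad\text{for all }j .$$

Pass to a subsequence along which $m_k/\ell\to\sqrt{2\theta_k}$ for each $k$. The numbers $\theta_k$ decrease to some $\theta\ge0$. The graph is covered once $L_{x_j}>a_j^2/2$ for all $j$, and not before $L_{x_j}\ge a_j^2/2$ for all $j$. Letting $k\to\infty$, every limit law of $\tau/\ell^2$ lies stochastically between $\mathsf T_{\theta-}$ and $\mathsf T_{\theta+}=\mathsf T_\theta$.

If $\theta=0$, the limit is also bounded below by the Brownian cover time of the circle. That time equals $\mathsf T_0$, because the local time of linear Brownian motion is positive in the interior of its range.

If $\theta>0$, we need $\mathsf T_{\theta-}=\mathsf T_\theta$ almost surely. Otherwise $\min\mathsf L$, evaluated at an independent exponential time, would have an atom at $\theta$. Lift the motion to the line. By Ray's theorem [28], given the endpoints of the path, its local time is a diffusion in the space variable.

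Condition on this local time outside a short interval. On the event that it is positive throughout the interval, the law of its square root there is absolutely continuous with respect to a Brownian bridge. Adding a positive Cameron–Martin bump strictly increases the minimum of $\mathsf L$ over any compact subinterval, so that minimum has no atoms on this event. Countably many such subintervals account for every positive value of $\min\mathsf L$. This proves (v).

All cases of Theorem 1.2 have now been treated. For Corollary 1.3, observe that $\sigma=O(H)$ in (i)–(iii), that $H=o(\sigma)$ in (iv), and that $H\asymp\sigma\asymp t_{\rm rel}$ in (v). ∎

## 9. Further remarks and open problems

1. The same theorems hold for the discrete-time walk. The number of jumps made by time $\tau$ differs from $\tau$ by $O(\sqrt{t_{\rm cov}})=o(H)$.

2. The bound on the degree cannot simply be dropped. Join two copies of the complete graph $K_d$ by a perfect matching. The time needed inside each copy is $d\log d+O(d)$, while the division of time between the copies has Gaussian fluctuations of order $d\sqrt{\log d}$. The limit is the absolute value of a normal variable. What is the full list of limit laws when the degree is unbounded?

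3. Our argument bypasses the centring constants. In case (ii) it would be interesting to find $c_n$ up to $o(H)$, uniformly as $\gamma_n\uparrow2$. For $\mathbb Z_N^2\times\mathbb Z_k$, this amounts to describing how the $\log\log N$ correction disappears as $k$ grows.

## References

1. Y. Abe, Second-order term of cover time for planar simple random walk, *J. Theoret. Probab.* 34 (2021).
2. D. Aldous and M. Brown, Inequalities for rare events in time-reversible Markov chains I, *IMS Lecture Notes* 22 (1992).
3. R. Arratia, L. Goldstein and L. Gordon, Two moments suffice for Poisson approximations: the Chen–Stein method, *Ann. Probab.* 17 (1989).
4. D. Belius, Gumbel fluctuations for cover times in the discrete torus, *Probab. Theory Related Fields* 157 (2013).
5. D. Belius and N. Kistler, The subleading order of two dimensional cover times, *Probab. Theory Related Fields* 167 (2017).
6. D. Belius, J. Rosen and O. Zeitouni, Tightness for the cover time of the two dimensional sphere, *Probab. Theory Related Fields* 176 (2020).
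7. I. Benjamini, H. Finucane and R. Tessera, On the scaling limit of finite vertex transitive graphs with large diameter, *Combinatorica* 37 (2017).
8. N. Berestycki, J. Hermon and L. Teyssier, On the universality of fluctuations for the cover time, arXiv:2202.02255.
9. M. Biskup and O. Louidor, Extreme local extrema of two-dimensional discrete Gaussian free field, *Comm. Math. Phys.* 345 (2016).
10. E. Bolthausen, J.-D. Deuschel and G. Giacomin, Entropic repulsion and the maximum of the two-dimensional harmonic crystal, *Ann. Probab.* 29 (2001).
11. M. Bramson and O. Zeitouni, Tightness for a family of recursion equations, *Ann. Probab.* 37 (2009).
12. S. Chatterjee, *Superconcentration and Related Topics*, Springer, 2014.
13. A. Cortines, O. Louidor and S. Saglietti, A scaling limit for the cover time of the binary tree, *Adv. Math.* 391 (2021).
14. A. Dembo, Y. Peres, J. Rosen and O. Zeitouni, Cover times for Brownian motion and random walks in two dimensions, *Ann. of Math.* 160 (2004).
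15. A. Dembo, J. Rosen and O. Zeitouni, Limit law for the cover time of a random walk on a binary tree, *Ann. Inst. H. Poincaré Probab. Statist.* 57 (2021).
16. A. Dembo, J. Rosen and O. Zeitouni, Limit law for Brownian cover time of the two dimensional torus, arXiv:2610.03555.
17. J. Ding, J. R. Lee and Y. Peres, Cover times, blanket times, and majorizing measures, *Ann. of Math.* 175 (2012).
18. B. Duplantier, R. Rhodes, S. Sheffield and V. Vargas, Critical Gaussian multiplicative chaos: convergence of the derivative martingale, *Ann. Probab.* 42 (2014).
19. M. Kotani and T. Sunada, Albanese maps and off diagonal long time asymptotics for the heat kernel, *Comm. Math. Phys.* 209 (2000).
20. Y. Le Jan, *Markov Paths, Loops and Fields*, Springer, 2011.
21. O. Louidor and S. Saglietti, A limit in law for the cover time and last visited vertex of wired planar domains, arXiv:2602.21277.
22. T. Lupu, From loop clusters and random interlacements to the free field, *Ann. Probab.* 44 (2016).
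23. T. Lupu, C. Sabot and P. Tarrès, Inverting the coupling of the signed Gaussian free field with a loop-soup, *Electron. J. Probab.* 24 (2019).
24. R. Lyons and S. Oveis Gharan, Sharp bounds on random walk eigenvalues via spectral embedding, *Int. Math. Res. Not.* (2018).
25. E. Nummelin, A splitting technique for Harris recurrent Markov chains, *Z. Wahrsch. Verw. Gebiete* 43 (1978).
26. L. Pitt, Positively correlated normal variables are associated, *Ann. Probab.* 10 (1982).
27. E. Powell, Critical Gaussian multiplicative chaos: a review, arXiv:2006.13767.
28. D. Ray, Sojourn times of diffusion processes, *Illinois J. Math.* 7 (1963).
29. A. Shamov, On Gaussian multiplicative chaos, *J. Funct. Anal.* 270 (2016).
30. R. Tessera and M. Tointon, A finitary structure theorem for vertex-transitive graphs of polynomial growth, *Combinatorica* 41 (2021); arXiv:1908.06044.
31. W. Werner, On the spatial Markov property of soups of unoriented and oriented loops, *Séminaire de Probabilités XLVIII* (2016).
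32. A. Zhai, Exponential concentration of cover times, *Electron. J. Probab.* 23 (2018).
33. Y. Zhou, A limit law for the cover time of the two-dimensional discrete torus, arXiv:2610.01852.
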